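\documentclass[12pt,reqno]{amsart}
\usepackage[headings]{fullpage}
\usepackage[T1]{fontenc}
\usepackage{lmodern,amsmath,amsthm,amssymb,mathrsfs}
\usepackage[hidelinks]{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem*{thmA}{Theorem A}
\newtheorem*{thmB}{Theorem B}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}

\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Br}{Br}
\DeclareMathOperator{\depth}{depth}
\DeclareMathOperator{\ev}{ev}
\DeclareMathOperator{\pr}{pr}
\DeclareMathOperator{\Exp}{Exp}
\DeclareMathOperator{\Log}{Log}
\DeclareMathOperator{\Har}{Har}
\newcommand{\CC}{\mathbf C}
\newcommand{\PP}{\mathbf P}
\newcommand{\QQ}{\mathbf Q}
\newcommand{\ZZ}{\mathbf Z}
\newcommand{\LL}{\mathbf L}
\newcommand{\XX}{\mathscr X}
\newcommand{\YY}{\mathscr Y}
\newcommand{\EE}{\mathscr E}
\newcommand{\FF}{\mathscr F}
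\newcommand{\GG}{\mathscr G}
\newcommand{\BB}{\mathscr B}
\newcommand{\TT}{\mathscr T}
\newcommand{\PPP}{\mathscr P}
\newcommand{\MM}{\mathfrak M}
\newcommand{\wU}{\widetilde U}
\newcommand{\hU}{\widehat U}

\begin{document}

\title[Geometric Batyrev--Manin--Peyre for del Pezzo fibrations]{Geometric Batyrev--Manin--Peyre\\ for del Pezzo fibrations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove the motivic Batyrev--Manin--Peyre principle, in the weight topology, for every del Pezzo surface of degree at least two over the function field of a complex curve. The surface need not be split or isotrivial, and its singular fibres are arbitrary. Once an explicit thin set is removed, the normalised class of the space of sections is asymptotic to a motivic Tamagawa number. We deduce this from homological stability: in a range of degrees tending to infinity, algebraic and continuous sections have the same integral homology. The main new tool is a Lefschetz theorem for spaces of sections.
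\end{abstract}

\maketitle

\section*{Introduction}

Over the function field of a complex curve, the rational points of a Fano variety are the sections of a fibration. They vary in moduli, and counting them means computing a class in the Grothendieck ring of varieties. Peyre asked whether this class, suitably normalised, has a limit when the sections move away from the boundary of the dual of the effective cone \cite[Question 5.4]{Pey}. Faisant proved this for equivariant compactifications of vector groups \cite{Fai1}, in the weight topology of Bilu \cite{Bil}, and he formulated the expected answer in general \cite{Fai2}.

The known cases rely on a group action, an explicit parametrisation or the circle method. They include toric varieties \cite{Bou,Fai2}, hypersurfaces in exponentially many variables \cite{BB,Bur} and split quintic del Pezzo surfaces \cite{BFG}. The topological counterpart of the question is the comparison of holomorphic and continuous maps \cite{Seg,CJS}. It has been treated for quintic del Pezzo surfaces \cite{DT}, and for split quartic ones in a cone of classes \cite{DLTT}. The latter method also counts points on certain quartic fibrations over finite fields \cite{Tan}. For arbitrary del Pezzo fibrations, Lehmann and Tanimoto have studied the irreducible components of the spaces of sections \cite{LT}. For spheres in an arbitrary rationally connected variety, the comparison is known after gluing infinitely many rational curves \cite{Ber}, which gives no information in a given class.

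In this paper we treat del Pezzo fibrations, including all fibrations in cubic surfaces. Let $C$ be a smooth projective connected complex curve of genus $g$, let $X$ be a del Pezzo surface over $F=\CC(C)$, and let $\pi:\XX\to C$ be a model of $X$ with $\XX$ smooth and projective. We assume throughout that
\begin{equation}\tag{$*$}\label{star}
\parbox{0.8\textwidth}{$X$ has degree at least $2$, or $X$ has degree $1$ and no singular anticanonical curve of $X$ is defined over $F$.}
\end{equation}
Fix a non-empty finite set $S\subset C$ such that the fibres over $C_0=C\setminus S$ are smooth del Pezzo surfaces.

By a \emph{class} we mean the numerical class $\beta$ of a continuous section of the smooth locus of $\pi$. It singles out a connected component $\XX_v^\beta$ of the smooth locus of each fibre, and we put $J_\beta=\prod_{v\in S}\XX_v^\beta$. Choose generators $E_1,\dots,E_u$ of the effective cone of $X$, with closures $\EE_\nu\subset\XX$, and set
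\[
\depth(\beta)=\min_\nu\ \EE_\nu\cdot\beta .
\]
Let $M_\beta$ be the space of algebraic sections of class $\beta$ which do not belong to the thin set $Z\subset X(F)$ of Definition \ref{def:Z}. In degree at least $3$, this thin set consists of the points lying on a line.

\begin{thmA}
There are finite \'etale covers $\widetilde J_\beta\to J_\beta$ of degree $|\Br(X)|$ such that
\[
[M_\beta]\,\LL^{K_{\XX/C}\cdot\beta}-\LL^{2(1-g)}\,\frac{[\widetilde J_\beta]}{\LL^{2|S|}}\,\tau_S(X)\longrightarrow 0
\]
in the weight topology when $\depth(\beta)\to\infty$. Here $\tau_S(X)$ is the regularised motivic Euler product of the local densities $[\XX_v]\LL^{-2}$ over $C_0$.
\end{thmA}

The constant is defined in \S\ref{ss:euler}. If $X$ is split of Picard rank $\rho$, then $\Br(X)=0$, and for a fixed choice of the components $\XX_v^\beta$ the theorem reads
\[
[M_\beta]\,\LL^{K_{\XX/C}\cdot\beta}\longrightarrow
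\LL^{2(1-g)}\left(\frac{[\Pic^0(C)]\LL^{1-g}}{\LL-1}\right)^{\rho}\prod_{v\in C}(1-\LL^{-1})^{\rho}\frac{[\XX_v^\beta]}{\LL^2}.
\]
This is the shape found in \cite{Fai1} and predicted in \cite{Fai2}.

Theorem A is a consequence of a topological statement. Let $\Sigma\supset S$ be finite and let $j$ be a choice of a smooth point in each fibre over $\Sigma$. Write $\Gamma^j_\beta$ for the space of continuous sections of class $\beta$ through $j$. Write $U^j_\beta$ for the variety of those $\sigma\in M_\beta$ which pass through $j$ and satisfy $H^1(C,\sigma^*T_{\XX/C}(-\Sigma))=0$. Every model becomes \emph{adapted}, in the sense of \S\ref{ss:dp}, after blowing up over $S$.

\begin{thmB}
Assume that $\XX$ is adapted. For all $k$ and $n$ there is a constant $b$ such that
\[
H_i(U^j_\beta,\ZZ)\longrightarrow H_i(\Gamma^j_\beta,\ZZ)
\]
is an isomorphism whenever $i\leqslant k$, $|\Sigma|\leqslant n$ and $\depth(\beta)\geqslant b$.
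\end{thmB}

The main step shows that a homology class of small degree can be pushed to the locus where a vertical conic or cubic splits off. Having a base point is a linear condition on quasi-maps, so this is a hyperplane theorem in the spirit of \cite{GM}. The difficulty is that the hyperplane also contains degenerations in which the whole section falls into a line of $X$. We show that they contribute nothing by comparing the quasi-maps to $X$ with the quasi-maps to its blow-downs.

We do not obtain an explicit value of $b$, convergence for the dimension filtration, or the degree one surfaces excluded by \eqref{star}. The restriction to surfaces is also essential to our proof. In higher dimension a free curve can split off behind a chain of obstructed curves, and accumulating subvarieties need not be contractible.

The first section collects dimension estimates and topological tools. The second proves the Lefschetz theorem. In the third we show that a family of continuous sections becomes algebraic after gluing enough rational curves. The fourth section combines these results to prove Theorem B. In the last one we compute the Hodge class of the stable homology and deduce Theorem A.

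\section{Preliminaries}

\subsection{Del Pezzo surfaces and their models}\label{ss:dp}
Degrees of curves on a del Pezzo surface are anticanonical. Lines, conics and cubics are integral rational curves of degree $1$, $2$ and $3$. Constant maps count as free. We use the following facts over an algebraically closed field of characteristic zero.
\begin{itemize}
\item[(D1)] Every point lies on a very free curve \cite[IV.3.9]{Kol}.
\item[(D2)] The very free curves in a given ample class of degree at least $3$ form a non-empty irreducible family. A component of the space of free curves of degree at least $3$ either contains very free curves or generically consists of covers of conics \cite{Tes}, \cite[Theorem 1.6]{BLRT}.
\item[(D3)] The nef cone is generated by the classes of conic bundles and by pull-backs of lines under birational morphisms to $\PP^2$. The effective cone is generated by $(-1)$-curves and base point free classes.
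\end{itemize}
By (D3) we may take each $E_\nu$ to be a sum of lines or base point free. Assumption \eqref{star} says that every line defined over $F$ is a $(-1)$-curve.

\begin{lem}\label{lem:ram}
Let $V$ be a del Pezzo surface over an algebraically closed field of characteristic zero, and let $\psi:Y\to V$ be finite of degree at least $2$, with $Y$ normal and integral. On the minimal resolution $\widetilde Y$, the divisor $R=K_{\widetilde Y}-\psi^*K_V$ is semiample and non-zero. If the general member of a component of the space of free curves lifts to $Y$, the lift has $R$-degree zero.

In particular, a general very free curve does not lift to $Y$, and the curves of a very free component passing through a general point form an irreducible family.
\end{lem}

\begin{proof}
The divisor $R$ is effective. If $R\cdot G<0$ for a curve $G$, then $G^2<0$ and $K_{\widetilde Y}\cdot G=R\cdot G+\psi^*K_V\cdot G<0$. So $G$ is a $(-1)$-curve with $\psi^*K_V\cdot G=0$, which contradicts minimality. Thus $R$ is nef. It is semiample because $R-K_{\widetilde Y}$ is nef and big, and non-zero because $V$ is simply connected.

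A covering family of rational curves $\gamma$ on $\widetilde Y$ has dimension at most $-K_{\widetilde Y}\cdot\gamma-1$. Hence $R\cdot\gamma=0$ for the lifts of a component. Such curves cannot join two general points. The last assertion follows by taking for $Y$ the Stein factorisation of the evaluation map.
\end{proof}

For each component of the family of free conics of positive self-intersection on $X_{\overline F}$, normalise $X_{\overline F}$ in the function field of the universal curve. The union of these surfaces descends to a finite cover $\psi:Y\to X$, which is empty in degree at least $3$. Each geometric component of $Y$ has degree at least $2$, because the universal curve is \'etale over $X$ and two of its members meet. By Lemma \ref{lem:ram} these conics lift to fibres of the fibration defined by $R$. Consequently only finitely many fibres of a conic bundle lift to $Y$.

\begin{defn}\label{def:Z}
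Let $X_0\subset X$ be the union of the geometric lines, of the non-free conics, and of the smooth fibres of conic bundles which lift to $Y$. Let $\XX_0$ be its closure in $\XX$. We put
\[
Z=X_0(F)\cup\psi(Y(F)).
\]
\end{defn}

We call $\XX$ \emph{adapted} if it carries the following data:
\begin{itemize}
\item a very ample line bundle $H$ restricting to $-\ell K_X$ for some $\ell>0$;
\item for each line $E$ defined over $F$, a globally generated line bundle $H_E$ which defines on $X$ the contraction of $E$;
\item for each conic bundle $A$ defined over $F$, an extension $\varphi_A$ of $A$ to a morphism from $\XX$ to a ruled surface over $C$, and the pull-back $H_A$ of a very ample line bundle.
\end{itemize}
Any model is dominated by an adapted one which coincides with it over $C_0$. To see this, start from the closure of a pluri-anticanonical embedding and blow up over $S$ until the model is smooth and all these maps are morphisms. Until \S\ref{ss:final} we assume that $\XX$ is adapted.

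The \emph{height} of a curve $\sigma$ is $h(\sigma)=H\cdot\sigma/\ell$. For a section it differs from $-K_{\XX/C}\cdot\sigma$ by a bounded amount. Both $h(\beta)$ and $H_A\cdot\beta$ tend to infinity with $\depth(\beta)$.

\subsection{Dimension estimates}
A section $\sigma$ is \emph{$r$-free} if $H^1(\sigma^*T_{\XX/C}(-D))=0$ for every effective divisor $D$ of degree at most $r$. The \emph{deficit} of an irreducible family $N$ of sections of height $h$ is $h-\dim N$. Estimates of the following kind go back to \cite{LT,LRT}.

\begin{lem}\label{lem:dim}
Let $N$ be an irreducible family of sections of height $h$. Let $Y'\to X$ be a finite normal cover whose geometric components have degree at least $2$.
\begin{enumerate}
\item There is a constant $c_0$ such that $\dim N\leqslant 2h+c_0$, and $\dim N\leqslant h+c_0$ unless the sections lie on a line defined over $F$.
\item For each $c$ there is $c'$ with the following property. If $N$ has deficit at most $c$ and its members lift to $Y'$, then $N$ has a rational map to a variety of dimension at most $c'$ whose fibres do not cover $\XX$.
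\item For all $c$ and $r$ there is $b$ with the following property. Suppose that $N\not\subset Z$ has deficit at most $c$, and that $h$ and all the $H_A$-degrees are at least $b$. Then $N$ covers $\XX$, and its general member is $r$-free and does not lift to $Y'$.
\end{enumerate}
\end{lem}

\begin{proof}
If $N$ covers $\XX$, then $\sigma^*T_{\XX/C}$ is generically generated for general $\sigma\in N$, so that $\dim N\leqslant -K_{\XX/C}\cdot\sigma+2$.

Suppose that $N$ sweeps out a surface with generic fibre $W$. On a resolution of this surface let $\Phi$ be a fibre, and let $H'$ be nef with $H'\cdot\Phi>0$. The Hodge index theorem gives
\[
0\leqslant H'^2\leqslant 2(H'\cdot\Phi)(H'\cdot\sigma)-(H'\cdot\Phi)^2\sigma^2 .
\]
Since $\dim N\leqslant\sigma^2+1$, the choice $H'=H$ yields
\begin{equation}\label{eq:surface}
\dim N\leqslant \frac{2h}{\deg W}+1 .
\end{equation}
If $W$ is a fibre of a conic bundle $A$, the choice $H'=H-\ell\varepsilon H_A$, with $\varepsilon>0$ small and fixed, yields $\dim N\leqslant h-\varepsilon H_A\cdot\sigma+1$. If $W$ is not rational then $\dim N\leqslant1$. This proves (1). It also shows that a non-covering family of bounded deficit, whose height and $H_A$-degrees are large, is contained in $Z$.

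For (2) we may assume that $N$ covers $\XX$. By Lemma \ref{lem:ram} a multiple of $R$ contains a pencil. Choose a smooth model of $Y'$ over $\XX$ on which this pencil is a morphism to $\PP^1$. The first estimate of the proof, applied to this model, bounds the degree of the ramification divisor on the lifted sections. Hence their projections to $\PP^1$ have bounded degree, and these projections give the required map.

For (3), the general member of $N$ is $r$-free if evaluation at $r+2g$ general points is dominant. If it is not dominant, we fix the values one at a time and find, through a general member, a non-covering subfamily of deficit at most $c+2(r+2g)$. If the members lift to $Y'$, such a subfamily is provided by (2). In both cases $N\subset Z$.
\end{proof}

\subsection{Framed stable maps}\label{ss:framed}
A stable map of genus $g$ and degree one over $C$ consists of a section, its \emph{handle}, and of vertical trees of rational curves. Having a handle in $Z$ is a closed condition, by properness of the spaces of stable maps to $\XX_0$ and to a finite model of $Y$.

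Consider the stable maps $f$ of class $\beta$, with one marked point mapping to each point of $j$, which satisfy the following conditions. The handle is not in $Z$, the vertical components are free and lie over $C_0$, and $H^1$ of $f^*T_{\XX/C}$ twisted down by the marked points vanishes. These maps form a smooth stack with normal crossing boundary. Let $\wU^j_\beta$ be its real oriented blow-up. Its points are such maps together with a \emph{framing}, that is, a smoothing direction, at each node. Framed maps have no automorphisms. So $\wU^j_\beta$ is a manifold with corners, homotopy equivalent to its interior $U^j_\beta$.

Let $q\in\Sigma\setminus S$ and let $\theta$ be a framed free curve through $j(q)$. To \emph{park} $\theta$ at $q$ is to insert over $q$ a constant component carrying the marked point, and to attach $\theta$ to it with fixed framings. On compact families this is homotopic to attaching a small deformation of $\theta$ very close to $q$. On continuous sections the same operation is a homotopy equivalence. We obtain, up to homotopy, maps of pairs
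\[
\theta_*:(\Gamma^j_\beta,U^j_\beta)\longrightarrow(\Gamma^j_{\beta+\theta},U^j_{\beta+\theta}).
\]
They commute with each other and depend only on the deformation class of $\theta$ through $j(q)$. If $\theta$ is a smoothing of a bouquet of free curves $\theta_i$ through $j(q)$, then $\theta_*$ is the product of the $\theta_{i*}$. These homotopies come from moving the curves on the constant component and smoothing nodes.

\subsection{Two topological tools}
\begin{lem}\label{lem:leray}
Let $W\to W'$ be a map of spaces over a manifold $J$, each of which is a submersion or a Serre fibration over $J$. If $H_i(W'_y,W_y)=0$ for all $i<k$ and all $y\in J$, then $H_i(W',W)=0$ for $i<k$. Moreover $H_k(W',W)$ is spanned by the images of the groups $H_k(W'_y,W_y)$, for $y$ in any dense subset of $J$.
\end{lem}

\begin{proof}
A submersion is a product near a compact subset of a fibre. So the groups $H_q(W'_y,W_y)$, twisted by the orientation of $J$, are the stalks of a sheaf $\mathscr H_q$. There is a Leray spectral sequence $H_c^{\dim J-p}(J,\mathscr H_q)\Rightarrow H_{p+q}(W',W)$, which gives the vanishing. The functor $H_c^{\dim J}$ is right exact, and $\mathscr H_k$ is a quotient of a sum of constant sheaves on balls, extended by zero. This gives the second assertion.
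\end{proof}

We also use perverse sheaves with coefficients in a field $\Lambda$ \cite[\S4]{BBD}.
\begin{itemize}
\item[(P1)] The category ${}^pD^{\geqslant e}$ is preserved by $Rf_*$ for $f$ quasi-finite and by $Rf_!$ for $f$ affine. Restriction to the zero locus of a function lowers $e$ by at most $1$. A proper direct image lowers $e$ by at most the dimension of the fibres.
\item[(P2)] For a complex in ${}^pD^{\geqslant e}$, removing a closed subvariety of dimension at most $e-k-2$ does not change the cohomology in degrees $\leqslant k$ over any analytic open set.
\end{itemize}

\section{A Lefschetz theorem for spaces of sections}

\subsection{Statement}
Fix integers $k,n,b\geqslant0$, a datum $(\Sigma,j)$ with $|\Sigma|\leqslant n$, and a class $\beta$ of non-negative depth and of height $h$. A vertical curve $\gamma$ is \emph{$b$-admissible} if $\EE_\nu\cdot\gamma=0$ for every $\nu$ such that $\EE_\nu\cdot\beta\leqslant b$.

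Let $P=\{p_1,\dots,p_M\}$ be disjoint from $\Sigma$ and taken from a fixed set of $M+n$ general points of $C$. Write $X_i$ for the fibre over $p_i$, and put $X_i^\circ=X_i\setminus\XX_0$ and $X^P=\prod X_i$. A \emph{simple bubble} over $p_i$ is an immersed conic or cubic in $X_i$ with two distinct marked points, its \emph{root} and its \emph{tip}. Its normal bundle has degree $0$ or $1$. So it is free, and the images of the root and the tip determine it up to finitely many choices.

Let $\MM$ be the coarse moduli space of stable maps of genus $g$ and class $\beta$, with one marked point mapping to each point of $j$ and one mapping to each $X_i$. The latter points define $\ev:\MM\to X^P$. Let $\hU\subset\MM$ be the open set of maps whose handle lies in some $U^j_{\beta'}$ and whose trees are all $b$-admissible simple bubbles over points of $P$, attached by the root and marked at the tip. It is smooth of dimension $e=h+O(1)$, and $\iota:U^j_\beta\to\hU$ is the complement of a normal crossing divisor. Let $\wU^P$ be the real oriented blow-up of $\hU$ and let $\partial$ be its boundary.

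\begin{prop}\label{prop:lef}
There are $M>k$ and $h_1$, depending only on $\XX,k,n,b$, such that for $h\geqslant h_1$ there exist $b$-admissible simple bubbles, and
\[
H_i(\wU^P,\partial;\ZZ)=0\qquad\text{for } i\leqslant k .
\]
\end{prop}

If $h$ is large, the sum of the $E_\nu$ with $\EE_\nu\cdot\beta\leqslant b$ is not big. So it is orthogonal to a non-zero nef class, and (D3) provides an admissible simple bubble. It remains to prove that $H^i(\hU,\iota_!\Lambda)=0$ for $i\leqslant k$ and every field $\Lambda$.

We use constants
\[
c_1,\ r,\ m_1,\ M_1,\ b_1,\ k_2,\ m_2,\ h_0,\ M,\ h_1,
\]
each sufficiently large in terms of $\XX,k,n,b$ and of the preceding ones. There are two cases.
\begin{itemize}
\item \emph{Case I}: $H_A\cdot\beta\geqslant b_1$ for every conic bundle $A$ over $F$. We put $(m,k')=(m_1,k+1)$ and $\TT=T_{\XX/C}$.
\item \emph{Case II}: $H_A\cdot\beta<b_1$ for some $A$. We put $(m,k')=(m_2,k_2)$, and $\TT$ is the line bundle of vector fields tangent to the fibres of $\varphi_A$. Its degree on any handle $\sigma$ occurring in $\MM$ is $h(\sigma)+O(b_1)$.
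\end{itemize}

\subsection{Reduction to the locus of bubbles}\label{ss:reduction}
Let $V\subset X^P$ be the open set of points with at most $k'$ coordinates outside the $X_i^\circ$. In Case I we shrink $V$ further. For each family of deficit at most $c_1$ and height at most $h$ which lifts to $Y$, and each $I\subset\{1,\dots,M_1\}$ with $|I|\geqslant M_1/2$, we remove the points whose $I$-coordinates lie in the closure of the values of this family. By Lemma \ref{lem:dim}(2) the removed set has codimension at least $k+2$.

The set $\hU\setminus\ev^{-1}(V)$ has codimension at least $k+2$ in $\hU$. It suffices to check this on the strata with at most $k+1$ bubbles. In Case I, Lemma \ref{lem:dim}(3) shows that evaluation at any $M_1$ of the points is smooth on these strata outside codimension $k+2$. In Case II, a handle outside $Z$ meets the components of $\XX_0$ contracted by $\varphi_A$ at $O(b_1)$ points. At any $k+2$ other points of $P$ its values move independently along the conics of $A$, because $\TT$ has large degree, and these conics are not contained in $\XX_0$.

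The complex $\iota_!\Lambda$ lies in ${}^pD^{\geqslant e}$. By (P2) it is therefore enough to show that $R\ev_*\iota_!\Lambda$ vanishes on $V$ in degrees $\leqslant k$. This is a local question. So we fix a set $I_0$ of at least $M-k'$ indices and replace $V$ by the open set where $x_i\in X_i^\circ$ for all $i\in I_0$. From now on all spaces are restricted to $V$, and cohomology is taken over an arbitrary analytic open subset of $V$.

Choose $m$ indices in $I_0$, which we call \emph{forced}. Let $\MM_0\subset\MM$ be the closed set of maps having a tree over every forced point. Let $\FF$ be the derived direct image of $\iota_!\Lambda$ under $\hU\to\MM$.

Let $L$ be $H$ or one of the $H_E$, with a basis of sections $(s_a)$. Let $Q_L$ be the space of pairs formed by a line bundle of degree $L\cdot\beta$ on $C$ and a non-zero tuple of sections indexed by $a$, up to scalars. It is projective over a component of $\Pic(C)$. We have the usual proper map
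\[
\rho_L:\MM\longrightarrow Q_L\times V,
\]
which replaces each tree by a base point of multiplicity its $L$-degree. We recall its local form. Near a tree, choose a general section $s$ of $L$, and let $\chi(z)$ be the characteristic polynomial of a coordinate $z$ of $C$ on the divisor of $s$ in the universal curve. Then $\chi/s$ is regular, and the tuple is $(\chi s_a/s)$.

The restriction of $\rho_L$ to $\hU$ is quasi-finite. Hence $R\rho_{L*}\FF$ lies in ${}^pD^{\geqslant e}$.

For a forced index $i$, the value of the tuple at $p_i$ is a multiple $t_i$ of the coordinate vector of $x_i$. Since $x_i$ lies on no line, $t_i$ vanishes exactly when there is a tree over $p_i$. Thus $\MM_0$ is the preimage of $\{t_i=0\text{ for all forced }i\}$, for every choice of $L$. Locally on $V$, the complement of this set in the image of $\rho_L$ is a union of $m$ open sets which are affine over $\Pic(C)$. By (P1), the proper direct image of $R\rho_{L*}\FF$ from this complement to $V$ vanishes in degrees less than $e-g-m-2M$. As $h\geqslant h_1$, we obtain
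\begin{equation}\label{eq:artin}
H^i(\hU,\iota_!\Lambda)=H^i(\MM_0,\FF)\quad(i\leqslant k),\qquad R\rho_{L*}(\FF|_{\MM_0})\in{}^pD^{\geqslant e-m}.
\end{equation}
Call a subset of $Q_L\times V$ \emph{small} if its dimension is at most $e-m-k-2$. By (P2), removing from $\MM_0$ the preimage of a small closed set does not change $H^i(\MM_0,\FF)$ for $i\leqslant k$.

\subsection{Counting dimensions}
For a line $E$ defined over $F$, let $\MM_E\subset\MM_0$ be the locus where the handle lies on $E$ and has height greater than $h_0$. These loci are disjoint, since only finitely many sections lie on two lines.

\begin{lem}\label{lem:count}
There is a small closed set $T\subset Q_H\times V$ such that every point of $\MM_0$ outside $\rho_H^{-1}(T)$ and outside the $\MM_E$ has the following properties.
\begin{enumerate}
\item Its handle is not in $Z$, and is $r$-free in Case I.
\item Its trees other than simple bubbles have total height bounded in terms of $k,n$ in Case I, and of $k,n,b_1,k_2$ in Case II.
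\item It has a $b$-admissible simple bubble, which is a fibre of $\varphi_A$ in Case II.
\end{enumerate}
\end{lem}

\begin{proof}
Stratify $\MM_0\setminus\bigcup\MM_E$ so that all discrete data and all the properties considered below are constant on strata. Let $T$ be the union of the closures of the small images. Consider a stratum whose image is not small.

Let $N$ be its family of handles $\sigma$, and let $I_1$ be the set of indices $i$ such that there is a tree over $p_i$. Let $a_i$ be the degree of that tree, and let $d_i$ be the dimension of the set of possible $x_i$ for given $\sigma$. Let $a'$ be the total height of the other trees, and let $\mu$ be the number of parameters in their positions for given $\sigma$. The image has dimension at most $\dim N+\mu+\sum d_i$, and $h=h(\sigma)+a'+\sum a_i$. Hence
\begin{equation}\label{eq:count}
\sum_{i\in I_1}(a_i-d_i)+(a'-\mu)+\bigl(h(\sigma)+c_0-\dim N\bigr)\leqslant m+c_1 ,
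\end{equation}
where $c_1$ depends only on $k$ and $n$. We always have $\mu\leqslant a'$ and $d_i\leqslant\min(2,a_i)$. For $i\in I_0$ we have $a_i\geqslant2$ and $d_i\leqslant a_i-1$, because finitely many free conics pass through a given point.

Suppose that $\sigma\subset\XX_0$. Then $I_0\subset I_1$, and the last term of \eqref{eq:count} is at least $-h_0$ by Lemma \ref{lem:dim}(1). This gives $M-k'-h_0\leqslant m+c_1$, which is false.

So $\sigma\not\subset\XX_0$, and the last term is non-negative. A tree of degree one has finitely many possible positions, whence $\mu\leqslant a'/2$. The forced indices contribute at least $m$ to \eqref{eq:count}. It follows that $N$ has deficit at most $c_1$, that $a'\leqslant2c_1$ and that $|I_1|\leqslant m+c_1+k'$. Moreover the trees with $a_i\geqslant4$ have total degree at most $4c_1$.

In Case I, $\sigma$ does not lift to $Y$, by the definition of $V$ and since $|I_1|\leqslant M_1/2$. So $\sigma\notin Z$, and $\sigma$ is $r$-free by Lemma \ref{lem:dim}(3). Let $i\in I_0$ with $a_i\leqslant3$, and suppose that the tree is not a simple bubble. Then $(\sigma(p_i),x_i)$ lies in a fixed subset of $X_i\times X_i^\circ$ of dimension at most $a_i$. Indeed, for $a_i=2$ the two points coincide. For $a_i=3$, either $\sigma(p_i)\notin X_i^\circ$, or the points coincide, or they lie on a conic or on a non-immersed cubic; these curves move in families of dimension at most one. Evaluation at $c_1+1$ points is smooth on $r$-free sections. So $c_1+1$ such indices would each lower the count by one more, contradicting \eqref{eq:count}.

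In Case II, fix $\varphi_A\circ\sigma$. This leaves a family of bounded deficit on a smooth conic $W\not\subset X_0$. If it lifted to $Y$, it would lie on a cover of $W$ of degree at least $2$, which contradicts the argument for \eqref{eq:surface}. So $\sigma\notin Z$. Fewer than $b_1$ trees have positive $H_A$-degree. Any other tree of degree at most $3$ over a point of $I_0$ is the fibre of $\varphi_A$ through $x_i$. It is a simple bubble unless $x_i=\sigma(p_i)$, and in that case $d_i=0$, which happens at most $c_1$ times.

This proves (1) and (2). Finally, $\EE_\nu\cdot\sigma$ is bounded below and simple bubbles are nef. By (2), the number of inadmissible simple bubbles is therefore bounded independently of $m$. This gives (3).
\end{proof}

\subsection{Local structure along a simple bubble}
\begin{lem}\label{lem:local}
The stalk of $\FF$ vanishes at every point $f$ with the properties of Lemma \ref{lem:count}.
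\end{lem}

\begin{proof}
Let $B$ be the base of a semi-universal deformation of $f$. Write $\pr:\mathscr C\to C\times B$ for the universal curve and $\mathbf f:\mathscr C\to\XX$ for the universal map. Let $\sigma$ be the handle of $f$, let $p$ be the point below the bubble given by (3), and let $\varepsilon:B\to\CC$ be the smoothing parameter of its node. Let $D$ consist of $\Sigma$ and of the points of $P$ below a tree which is not a simple bubble. Put $\GG=\pr_*\mathbf f^*\TT(-D)$.

We claim that $\GG$ has no first direct image on $B$. By base change in top degree it suffices to prove that $H^1(C,\GG|_{C\times\{f\}})=0$. The map $\GG|_{C\times\{f\}}\to\sigma^*\TT(-D)$ is an isomorphism away from the trees. In Case I it is surjective at simple bubbles, because they are free. Choose $c$ such that $\TT(cH)$ is globally generated, and multiply its sections by $(\chi/s)^c$, in the notation of \S\ref{ss:reduction}. This shows that at a tree of $H$-degree $d$ the cokernel is killed by $z^{cd}$. The claim now follows from (1) and (2) in Case I, and from the large degree of $\sigma^*\TT$ in Case II.

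Let $\Delta$ be a small disc around $p$. The bubble is free and $\Delta$ is Stein. So the family over $\Delta\times B$ has a first order deformation which moves $\varepsilon$ with non-zero speed, and which preserves $\varphi_A$ in Case II. Over $C\setminus\{p\}$ take the trivial deformation. On an annulus the two differ by a section of $\GG$, which is a coboundary by the claim. After correction they glue, and they define a vector field $\xi$ on $B$ such that $\xi(\varepsilon)$ is a unit.

The flow of $\xi/\xi(\varepsilon)$ identifies $B$ with a product $B'\times\{|\varepsilon|<\varepsilon_0\}$. It preserves the other nodes and the trees over $D$. The condition that the handle is not in $Z$ holds on all of $B$. The condition on $H^1$ of the handle says that the corresponding stratum of $B$ has a tangent space of the expected dimension, so it is invariant under the flow. Thus the preimage of $\hU$ in $B$ is also a product. On it, $\iota_!\Lambda$ is an external product with the extension by zero from the punctured disc, and the latter has no cohomology. Finally the automorphisms of $f$ act freely on this preimage, so the vanishing descends to $\MM$.
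\end{proof}

\subsection{Sections lying on a line}
\begin{proof}[End of the proof of Proposition \ref{prop:lef}]
Put $\MM_0'=\MM_0\setminus\rho_H^{-1}(T)$. The sets $\MM_E\cap\MM_0'$ are closed in $\MM_0'$, since the remaining handles in $\XX_0$ lie over $T$. They are disjoint, and they support $\FF$ by Lemma \ref{lem:local}. So for $i\leqslant k$,
\[
H^i(\MM_0,\FF)=H^i(\MM_0',\FF)=\bigoplus_E H^i(\MM_E\cap\MM_0',\FF).
\]

Fix $E$ and consider $\rho_E=\rho_{H_E}$. A point of $Q_H$ determines the handle and the positions of the trees. Hence $\rho_E$ takes finitely many values on each fibre of $\rho_H$, and $\rho_E(\rho_H^{-1}(T))$ is small. On $\MM_E$ the map $\rho_E$ forgets the handle. In the notation of \eqref{eq:count}, the image of a stratum has dimension at most $a'+\sum a_i+k'\leqslant h-h_0+k'$. So $\rho_E(\MM_E)$ is small too.

Let $T_E$ be the closure of the union of these two images. Restriction from $\MM_0$ to $\MM_0\setminus\rho_E^{-1}(T_E)$ is injective on $H^i$, by \eqref{eq:artin} for $L=H_E$. It also kills the summand indexed by $E$. So every summand is zero.
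\end{proof}

\section{Stable approximation of continuous sections}

The idea of cancelling $\bar\partial f$ by gluing many bubbles is due to Donaldson \cite{Don}; see also \cite{Gou,DGX}. For spheres in a fixed variety and a suitable stabilising curve, Proposition \ref{prop:stable} below is due to Beraldo \cite{Ber}, whose proof also uses double covers and parked bubbles. We need it for sections and for a prescribed curve. The substitution $w=\zeta^d$ used below comes from the approximate solution of Riemann--Hilbert problems \cite{DF}.

\subsection{Transport of rational curves}
\begin{lem}\label{lem:transport}
Let $c:[0,1]\to\XX$ be a path lying over an embedded arc of $C_0$. Let $\theta$ be a very free curve of ample class through $c(0)$, and let $\gamma$ be a framed very free curve through $c(1)$. For $N$ large, a row of $N$ copies of $\theta$ attached near $c(0)$ can be deformed, through configurations of framed trees of free curves attached along $c$, to a configuration in which $\gamma$ alone is attached at $c(1)$. The deformation extends continuously to all paths close to $c$.
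\end{lem}

\begin{proof}
Evaluation is a submersion on free trees, which gives the last assertion. By (D1) we can cut $[0,1]$ into intervals, on the $i$-th of which there is a continuous family of very free curves $\gamma_i(t)$ through $c(t)$, with $\gamma_1(0)=\theta$.

We move along $c$ a tree with two components: a \emph{carrier} close to $\gamma_i(t)$, and a very free \emph{load} of ample class attached to the carrier. At the start the load is a smoothing of $N-1$ copies of $\theta$. Let the carrier range over a small ball of curves through $c(t)$. For fixed $t$ the space of such trees is connected. Indeed the attaching point of the load ranges over an open subset of the fibre, and the loads through a general point form an irreducible family, by (D2) and Lemma \ref{lem:ram}. A submersion onto an interval with connected fibres has sections with prescribed ends. So we can cross the $i$-th interval and arrive at any such tree.

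At the end of the interval we attach the load at a general point of the carrier close to $c(t)$. By (D2) the load degenerates to a curve close to $\gamma_{i+1}(t)$ carrying a new very free load, whose class is still ample if $N$ is large. We slide this subtree to $c(t)$ and off the old carrier, which stays behind.

At the last step we let the load degenerate to two curves meeting at its attaching point, one of them close to $\gamma$, and we slide off only that one. Its framing can be rotated freely.
\end{proof}

\subsection{Approximation}
\begin{prop}\label{prop:stable}
Let $q\in\Sigma$ be a general point of $C$. Let $\theta$ be a very free curve of ample class through $j(q)$ which is not contained in $\XX_0$ or in the branch locus of $Y$, and which does not lift to $Y$. Then every element of $H_k(\Gamma^j_\beta,U^j_\beta)$ is killed by a power of $\theta_*$.
\end{prop}

\begin{proof}
Represent the element by a family $(f_\lambda)$ over a finite polyhedral pair $(\Pi,\Pi_0)$. We apply $\theta_*$ once. Finitely many loops on $\theta$ witness that it does not lift to $Y$. So any algebraic section which is uniformly close to $f_\lambda$ along small perturbations of these loops lies outside $Z$.

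We may assume that each $f_\lambda$ is smooth, and holomorphic near $\Sigma$. We may also assume that $f_\lambda\in U^j$ near the closure of an open neighbourhood $\Pi_1$ of $\Pi_0$.

\smallskip
\emph{Step 1: local choices.} Cut $C$ into a polygon with centre $q$, having the other points of $\Sigma$ among its vertices. Let $C'$ be the closed polygon minus small neighbourhoods of $\Sigma$. For each $(\lambda,z)\in(\Pi\setminus\Pi_1)\times C'$ choose a very free curve through $f_\lambda(z)$, and apply Lemma \ref{lem:transport} along the ray from $q$ to $z$.

By compactness we obtain a finite cover by open sets $V_\alpha\times C_\alpha$, with $V_\alpha\cap\Pi_0=\varnothing$, such that one transport serves on each of them. Moreover $f_\lambda(C_\alpha)$ lies in a product chart $(z,a)$ which carries a holomorphic family of very free curves $\gamma_\alpha(z,a;\cdot)$ with $\gamma_\alpha(z,a;0)=a$. For $0<t\leqslant1$ put
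\[
G_t(z,a,a;w)=\gamma_\alpha\Bigl(z,a;\frac{tw}{w^2-1}\Bigr).
\]
These curves are very free and send both $0$ and $\infty$ to $a$. After shrinking the charts, $G_1$ therefore extends to a holomorphic family $G_1(z,a,a';\cdot)$ sending $0$ to $a$ and $\infty$ to $a'$.

Let $(\chi_\alpha)$ be a partition of unity subordinate to the cover. Let $t_\alpha:\Pi\to[0,1]$ have compact support in $V_\alpha$ and be equal to $1$ near the projection of the support of $\chi_\alpha$.

\smallskip
\emph{Step 2: concentrating $\bar\partial f_\lambda$ in small holes.} Use fibrewise holomorphic charts centred at $f_\lambda$. A nearby section $\xi$ is then holomorphic when $\bar\partial\xi+N_\lambda(\xi)=0$, where $N_\lambda$ involves no derivative of $\xi$. Write
\[
\bar\partial\xi+N_\lambda(\xi)=N_\lambda(0)+D_\lambda\xi+R_\lambda(\xi),
\]
with $R_\lambda$ of order two. Let $D_\lambda$ act on $W^{1,p}$ sections vanishing on $\Sigma$, for some $p>2$. Add a finite-dimensional space of smooth forms $\eta$ supported in $C'$, so that $(\xi,\eta)\mapsto D_\lambda\xi-\eta$ is surjective. Choose a right inverse which is continuous in $\lambda$ and has $\eta=0$ on $\Pi_1$.

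On a fine mesh choose small discs $\{|\zeta|\leqslant1\}$ in the interior of the polygon, called \emph{holes}, such that the discs $\{|\zeta|\leqslant4\}$ are disjoint. Each hole has a type $\alpha$, and the holes of type $\alpha$ are equidistributed in $C_\alpha$ with a fixed positive density. A fixed multiple $\mu_\alpha$ of their indicator function tends weakly to that of $C_\alpha$ as the mesh is refined. With $\mu=\sum\chi_\alpha\mu_\alpha$, consider the equation
\[
\bar\partial\xi+N_\lambda(\xi)=\mu\,(N_\lambda(0)+\eta),
\]
or equivalently
\[
D_\lambda\xi-\eta=(\mu-1)(N_\lambda(0)+\eta)-R_\lambda(\xi).
\]
The first term on the right is bounded and tends weakly to $0$, uniformly in $\lambda$ and in bounded $\eta$. The right inverse is compact from $L^p$ to $C^0$. So for a fine mesh the contraction principle gives a solution which is continuous in $\lambda$ and uniformly small.

We obtain sections $f'_\lambda$ close to $f_\lambda$, and equal to $f_\lambda$ on $\Pi_1$. They are holomorphic except in holes whose type satisfies $t_\alpha(\lambda)=1$.

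\smallskip
\emph{Step 3: filling the holes.} Consider the following holomorphic data, continuous up to the boundary. There is a section $u$ through $j$ on the complement of the discs $\{|\zeta|<5/2\}$. For each hole there are two sections $a,a'$ on $\{4/3\leqslant|\zeta|\leqslant3\}$ and a section $v$ on $\{|\zeta|\leqslant3/2\}$. Such data form a Banach manifold \cite{For}. We require $a=a'$ when $t_\alpha(\lambda)<1$. For an integer $d$ put
\[
W_d=G_{t_\alpha(\lambda)}\bigl(z,a,a';(\zeta/2)^d\bigr),
\]
with $W_d=a$ when $t_\alpha(\lambda)=0$. We want $W_d=u$ on the outer overlap and $W_d=v$ on the inner one.

As $d\to\infty$ these equations converge in $C^1$, uniformly in $\lambda$, to $a'=u$ and $a=v$. The limit equations are solved by $u=a'=f'_\lambda$, with $a=v$ the non-negative part of the Laurent series of $f'_\lambda$.

Their linearisation is surjective. On $\Pi_1$ this holds with variations satisfying $\delta a=\delta a'$, because $f_\lambda\in U^j$. Elsewhere $a$ and $a'$ vary independently in at least one hole, so the obstruction is an $H^1$ on a bordered surface and vanishes. A partition of unity on $\Pi$ gives a continuous right inverse which varies $a-a'$ only where $t_\alpha=1$.

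For $d$ large, the implicit function theorem now gives algebraic sections $u_\lambda$, equal to $f_\lambda$ on $\Pi_0$. They are close to $f_\lambda$ outside the discs $\{|\zeta|\leqslant3\}$ with $t_\alpha(\lambda)>0$. The linearisation remains surjective at the solution, and it factors through the \v Cech differential of $u_\lambda^*T_{\XX/C}(-\Sigma)$. So this bundle has no $H^1$, and $u_\lambda\in U^j$. When $t_\alpha(\lambda)$ tends to $0$, each hole of type $\alpha$ splits off $2d$ framed copies of $\gamma_\alpha$, at the points where $(\zeta/2)^{2d}=1$.

\smallskip
\emph{Step 4: supplying the bubbles.} Join these points to a small circle around $q$ by disjoint arcs which avoid the other enlarged holes and are close to rays. Such arcs exist, because a homeomorphism close to the identity shrinks the enlarged holes to discs seen from $q$ under disjoint angles. Put a row of copies of $\theta$ at the beginning of each arc.

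Choose $\kappa_\alpha:\Pi\to[0,1]$ supported in $V_\alpha$ and equal to $1$ on the support of $t_\alpha$. Along the image under $u_\lambda$ of an arc of type $\alpha$, run the transport up to time $\kappa_\alpha(\lambda)$. We arrange that only the delivered curve enters the enlarged hole. Where $t_\alpha(\lambda)>0$ this curve has become part of $u_\lambda$, and we attach only the trees left behind.

The result is a continuous map $\Pi\to\wU^j_{\beta+N\theta}$ for some $N$. On $\Pi_0$ it is the given family with $N$ copies of $\theta$ attached near $q$. As a family of continuous sections it is homotopic, relative to $\Pi_0$, to the image of the given family under $\theta_*^N$. To see this, deform $a$ to $a'$, let the $t_\alpha$ and then the $\kappa_\alpha$ decrease to $0$, and contract $\xi$. Hence $\theta_*^N$ kills the given element.
\end{proof}

\section{Homological stability}

We prove by induction on $k$ that, for every $n$, the group
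\[
K(j,\beta)=H_k(\Gamma^j_\beta,U^j_\beta;\ZZ)
\]
vanishes when $|\Sigma|\leqslant n$ and $\depth(\beta)$ is large in terms of $k$ and $n$. This implies Theorem B. We assume the statement in all degrees less than $k$. The groups $K(j,\beta)$ are finitely generated, by \S\ref{ss:cont}.

\subsection{Classes coming from the boundary}
We consider two situations.
\begin{itemize}
\item[(a)] In $\wU^P$, let $\partial_i$ be the locus with a bubble over $p_i$.
\item[(b)] Let $q_1,\dots,q_m\in\Sigma\setminus S$ with $m>k$, and let $\gamma_i$ be a framed immersed conic or cubic through $j(q_i)$. Consider the points of $\wU^j_\beta$ whose tree over each $q_i$ is either absent or the parked curve $\gamma_i$. Among them, let $\partial_i$ be the locus where $\gamma_i$ is parked.
\end{itemize}
In (a), a bubble $\gamma$ with root $x'$ defines a map $\gamma_*:K((j,x'),\beta-\gamma)\to K(j,\beta)$.

\begin{lem}\label{lem:boundary}
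Assume that $\depth(\beta)$ is large in terms of $k$ and $n$ only. Let $\alpha\in K(j,\beta)$ be such that its boundary in $H_{k-1}(U^j_\beta)$ comes from $\partial=\bigcup\partial_i$. In situation \textup{(a)}, $\alpha$ is a sum of images of maps $\gamma_*$, with $\gamma$ admissible and $x'$ general. In situation \textup{(b)}, $\alpha\in\sum_i\gamma_{i*}K(j,\beta-\gamma_i)$.
\end{lem}

\begin{proof}
Write $\Gamma=\Gamma^j_\beta$. In (a), let $\BB_i$ be the manifold of framed admissible simple bubbles over $p_i$, mapped to $X_i$ by the tip. In (b), let $\BB_i$ and $X_i$ be points. For a non-empty set $I$ of indices put $\partial_I=\bigcap_{i\in I}\partial_i$ and $\Gamma_I=\Gamma\times_{\prod_IX_i}\prod_I\BB_i$.

Smoothing the nodes maps $\partial$ to $\Gamma$. Since $\Gamma\to\prod X_i$ is a fibration, we may take this map to be compatible with evaluation. We get a map of diagrams $\partial_I\to\Gamma_I$, hence up to homotopy a map from $\partial$ to the homotopy colimit $\Gamma'$ of the $\Gamma_I$. The homotopy fibre of $\Gamma'\to\Gamma$ is a join of more than $k$ non-empty spaces, so it is $(k-1)$-connected. Thus $H_k(\Gamma')\to H_k(\Gamma)$ is surjective and $H_{k-1}(\Gamma')\to H_{k-1}(\Gamma)$ is injective. A diagram chase shows that $\alpha$ comes from $H_k(\Gamma',\partial)$.

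In the Mayer--Vietoris spectral sequence of $(\Gamma',\partial)$, only the sets $I$ with $|I|\leqslant k+1$ contribute in degree $k$. For these, Lemma \ref{lem:dim}(3) allows us to replace $\partial_I$ by the open part of its interior on which the handle is unobstructed with its values at the roots fixed. This does not change homology in degrees $\leqslant k$. Then $\partial_I\to\prod_I\BB_i$ is a submersion. On each fibre, $\partial_I\to\Gamma_I$ is the inclusion
\[
U^{j,x'}_{\beta-\sum\gamma_i}\subset\Gamma^{j,x'}_{\beta-\sum\gamma_i},
\]
followed by the homotopy equivalence which inserts the bubbles. By the induction hypothesis and Lemma \ref{lem:leray}, $H_i(\Gamma_I,\partial_I)=0$ for $i<k$. So $H_k(\Gamma',\partial)$ is spanned by the groups $H_k(\Gamma_{\{i\}},\partial_i)$, and Lemma \ref{lem:leray} describes their generators.
\end{proof}

\subsection{Parking the bubbles}
Situation (a) adds a constraint each time it is used. We now trade these constraints for fixed ones.

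A \emph{type} $\PPP$ is an irreducible component of the variety of pointed immersed conics or cubics in the fibres over $C_0$. There are finitely many types, say $t$. Let $B\subset\XX$ be a proper closed set containing $\XX_0$, outside which every $\PPP\to\XX$ is a topological fibre bundle. The connected components of a fibre of this bundle are its \emph{sheets}.

Put $N=2k+2$ and $w=Nt$. Suppose that $\Sigma$ contains $w$ general points of $C$, called \emph{parking points}, at which the values of $j$ lie outside $B$.

\begin{lem}\label{lem:park}
There are $b$ and $h_2$, depending on $k$ and $n$, with the following property. Choose for each type $\PPP$ a set of $N$ parking points and, at each of them, a framed curve $\gamma_{\PPP,i}$ of type $\PPP$. If $\depth(\beta)\geqslant b$ and $h(\beta)\geqslant h_2$, then $K(j,\beta)$ is spanned by those subgroups $(\gamma_{\PPP,i})_*K(j,\beta-\gamma_{\PPP,i})$ for which $\depth(\beta-\gamma_{\PPP,i})\geqslant b$.
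\end{lem}

\begin{proof}
Take $b$ large enough for Lemmas \ref{lem:dim}(3) and \ref{lem:boundary} with $n+w$ constraints. Let $b'-b$ bound the numbers $\EE_\nu\cdot\gamma$ over all types. Removing a $b'$-admissible bubble then keeps the depth at least $b$.

Apply Proposition \ref{prop:lef}, with $b'$, and Lemma \ref{lem:boundary}(a) a total of $w$ times. We find that $K(j,\beta)$ is spanned by elements $\alpha$ obtained by attaching $w$ bubbles at distinct points, with roots outside $B$. Some type $\PPP$ occurs $N$ times, and we smooth the other bubbles into the handle. The boundary of $\alpha$ is then a compact family of handles carrying $N$ curves of type $\PPP$.

Call a section \emph{good} if it is not contained in $B$ and if the pull-back of the bundle $\PPP$ to it is connected. A section outside $B$ which is not good lifts to an intermediate cover of the Galois closure of the Stein factorisation of $\PPP\to\XX$. By Lemma \ref{lem:dim}(3) and general position, we may therefore assume that our handles lie in a relatively compact open set $\mathscr U$ of good sections through $j$.

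Let $q_1,\dots,q_N$ be the parking points chosen for $\PPP$. Take closed discs $D_i$ around them, so small that on $D_i$ all members of $\mathscr U$ stay in the domain of a local section of framed curves through $\gamma_{\PPP,i}$. Let $\mathscr W\to\mathscr U$ be the submersion which parametrises $N$ framed curves of type $\PPP$, attached outside $B$ over distinct points of $C\setminus\Sigma$, such that the $i$-th does not lie over $D_{i'}$ for $i'\neq i$. Let $O_i\subset\mathscr W$ be the open set where the $i$-th curve lies over a fixed small disc in $D_i\setminus\{q_i\}$ and is close to the local section.

The fibre of $\mathscr W$ over $\sigma$ is the complement of the diagonals in a product of $N$ connected manifolds $\PPP^{(i)}$. As in \cite{Tot}, the $q$-th direct image of the constant sheaf under this open inclusion is a sum of constant sheaves on diagonals with $N-q$ blocks. Such a diagonal has at least $N-2q$ singletons, and only a singleton $i$ can satisfy the condition defining $O_i$. Each pair $(\PPP^{(i)},O_i)$ has no $H^0$. By the K\"unneth formula, the cohomology of the diagonal relative to $\bigcup O_i$ vanishes in degrees less than $N-2q$. Hence the fibre of $(\mathscr W,\bigcup O_i)$ has no homology in degrees less than $N/2$, and by Lemma \ref{lem:leray} neither has the pair itself.

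So the boundary of $\alpha$ comes from $\bigcup O_i$. No other curve lies over $D_i$, so on $O_i$ we can move the $i$-th curve to $q_i$ and park it. Using cut-off functions, this deforms a compact cycle in $\bigcup O_i$ into $\bigcup\partial_i$. We conclude by Lemma \ref{lem:boundary}(b).
\end{proof}

\subsection{Proof of Theorem B}
Given $(\Sigma,j)$, add $w$ parking points taken from a fixed finite set. By Lemma \ref{lem:dim}(3), evaluation at these points is a submersion outside a set of large codimension. By Lemma \ref{lem:leray} it suffices to prove the vanishing of $K$ after prescribing, at the parking points, values in a fixed dense open set. We write $(\Sigma,j)$ for the enlarged datum.

Call a set $I$ of types \emph{ample} if every $\EE_\nu$ has positive degree on some member of $I$. For such a set and a parking point $q$, form the bouquet at $j(q)$ of two curves from every sheet of every type in $I$. Let $\theta_{I,q}$ be a general smoothing of it. Its class is invariant under monodromy and positive on the $E_\nu$, so it is ample.

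The curve $\theta_{I,q}$ is very free. Otherwise, by (D2), the bouquet would be supported on a single conic. This conic would have positive self-intersection, and its type would have a second sheet. As $j(q)$ is general, Lemma \ref{lem:ram} shows that $\theta_{I,q}$ satisfies the hypotheses of Proposition \ref{prop:stable}.

Now apply Lemma \ref{lem:park} repeatedly. It shows that $K(j,\beta)$ is spanned by images, under words in the operators $(\gamma_{\PPP,i})_*$, of groups $K(j,\beta_0)$ with $\depth(\beta_0)\geqslant b$ and $h(\beta_0)<h_2$. There are finitely many such $\beta_0$.

At each step we choose, for each type, the $N$ parking points at which this type has been used least in the current word, and at each of them the least used sheet. If a type is used $L$ times, it is then used at least $L/w-1$ times at all but $N-1$ parking points. Since $w=Nt$, some parking point $q$ has this property for all types.

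When $\depth(\beta)$ is large, the types which occur many times form an ample set $I$. So the word is divisible by $(\theta_{I,q})_*^{N'}$, where $N'$ tends to infinity with $\depth(\beta)$ at a rate independent of $(\Sigma,j)$. By Proposition \ref{prop:stable}, $K(j,\beta)=0$ when the depth is large in terms of $(\Sigma,j)$.

It remains to make the bound uniform. Let $\Omega_{N'}$ be the set of $(\Sigma,j)$ such that $K(j,\beta_0+N'\theta_{I,q})=0$ for all $\beta_0$, $I$ and $q$. On $\Omega_{N'}$ the preceding argument gives a bound which depends only on $N'$. These sets are constructible, by generic topological triviality of algebraic families. They cover the parameter variety, by what we have just proved. A countable constructible cover of a complex variety has a finite subcover, and this completes the induction. \qed

\section{Moduli spaces of sections: asymptotic behaviour}

\subsection{The motivic Tamagawa number}\label{ss:euler}
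A sequence in $K_0(\mathrm{Var}_\CC)[\LL^{-1}]$ tends to zero in the weight topology when the weights of its Hodge realisation tend to $-\infty$ \cite{Bil}. We therefore work in the Grothendieck ring of Hodge structures, completed in this direction. We use Saito's theory \cite{Sai} for the cohomology of variations of Hodge structure.

In this $\lambda$-ring, and in the corresponding ring of variations on $C_0$, put $\Exp(a)=\sum_m\mathrm{Sym}^m a$ for $a$ of negative weights, and let $\Log$ be the inverse of $\Exp$. We use Euler products in their $\lambda$-ring form (compare \cite{BH}):
\[
\prod_{v\in C_0}\mathscr V_v=\Exp\chi_c(C_0,\Log\mathscr V).
\]
Let $\mathscr N$ be the local system $\Pic(\XX_v)_\QQ$, placed in weight $0$. The local density is $\mathscr V=[\XX_v]\LL^{-2}=1+\mathscr N\LL^{-1}+\LL^{-2}$. The only term of non-negative weight in $\chi_c(C_0,\Log\mathscr V)$ is $\rho=\operatorname{rk}\Pic(X)$, which comes from $H^2_c(C_0,\mathscr N)$.

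\begin{defn}
We put $\tau_S(X)=\Exp\bigl(\chi_c(C_0,\Log\mathscr V)-\rho\bigr)$.
\end{defn}

Equivalently, with the Artin $L$-function $L_S(T)=\Exp(\chi_c(C_0,\mathscr N)T)$,
\[
\tau_S(X)=\bigl((1-\LL T)^\rho L_S(T)\bigr)\Big|_{T=\LL^{-1}}\ \prod_{v\in C_0}\Bigl(\sum_i(-\LL)^{-i}\wedge^i\mathscr N_v\Bigr)\frac{[\XX_v]}{\LL^2}.
\]

\subsection{Continuous sections}\label{ss:cont}
The space of all continuous sections through $j$ is homotopy equivalent to the space of sections over $C\setminus\Sigma$ which agree with a given one near $\Sigma$. The fibres are simply connected. So its set of components is a torsor under $H^2_c(C\setminus\Sigma,\pi_2)$, which is the group of Galois coinvariants of $\Pic(X_{\overline F})$. The components of a given numerical class form a torsor under the torsion subgroup. Since the Picard lattice is self-dual, this subgroup is dual to $H^1(F,\Pic X_{\overline F})=\Br(X)$.

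For $\Sigma=S$, the sets $\pi_0(\Gamma^j_\beta)$ thus form a covering of $J_\beta$ of degree $|\Br(X)|$. This is the \'etale cover $\widetilde J_\beta$ of Theorem A.

The fibrewise Postnikov tower presents each component $\Gamma^\circ$ of $\Gamma^j_\beta$ as the limit of a tower of principal fibrations. Their fibres are spaces of compactly supported sections of bundles of Eilenberg--MacLane spaces, and do not depend on $j$. Hence $\Gamma^\circ$ is nilpotent of finite type. By the Serre spectral sequence, its rational homology has unipotent monodromy over $\widetilde J_\beta$.

\subsection{The Hodge class of the stable homology}
From now on $\Sigma=S$. The next proof combines the bar construction in mixed Hodge theory \cite{Hai} with the rational homotopy theory of section spaces \cite{Hae}.

\begin{prop}\label{prop:hodge}
Let $U^\circ$ be a component of $U^j_\beta$ such that $H^i(\Gamma^\circ,\QQ)\to H^i(U^\circ,\QQ)$ is bijective for $i\leqslant k$. Then $[U^\circ]\LL^{-\dim U^\circ}\equiv\tau_S(X)$ modulo weights $\leqslant-k$.
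\end{prop}

\begin{proof}
By Poincar\'e duality the left side is the dual of $\chi(U^\circ)=\sum(-1)^i[H^i(U^\circ)]$. In this proof we accordingly complete towards large weights.

For a connected pointed space $V$, the cochains of the powers $V^p$ relative to their fat wedges, shifted by $p$, form the reduced bar complex. The first Eulerian idempotents in $\QQ[\mathfrak S_p]$ cut out a direct summand, the Harrison complex $\Har(V)$ \cite[\S4.5]{Lod}. For $V$ nilpotent of finite type it computes the indecomposables of a minimal model, shifted by one. In particular it takes fibrations of such spaces to exact triangles.

If $V$ is a smooth variety, $\Har(V)$ is built from morphisms of varieties. So $H^i(\Har V)$ carries a mixed Hodge structure, of weights at least $i+1$. The shuffle algebra is free commutative on the image of the first idempotents. Hence $\Exp\chi(\Har V)=1/\chi(V)$, that is,
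\begin{equation}\label{eq:log}
\chi(\Har V)=-\Log\chi(V).
\end{equation}

Blow up $\XX$ at the points of $j$, and remove the strict transforms of the fibres over $S$. We get a smooth morphism $\YY\to C$ whose fibres over $S$ are affine planes and whose sections are the sections of $\XX$ through $j$. Fix $\sigma\in U^\circ$. Define $\Har(\YY/C)$ in the same way from the fibre powers of $\YY$ and the section $\sigma$. By the Gysin sequence, its cohomology does not change when we restrict to $C_0$. The Leray spectral sequence and the fibrewise form of \eqref{eq:log} give
\[
\chi(\Har(\YY/C))=-\chi\bigl(C_0,\Log\chi(\XX_v)\bigr).
\]
Pull back along the evaluation maps $(U^\circ)^p\times C\to\YY\times_C\dots\times_C\YY$ and integrate over $C$. This gives morphisms of mixed Hodge structures
\begin{equation}\label{eq:slant}
H^{i+2}(\Har(\YY/C))(1)\longrightarrow H^i(\Har U^\circ).
\end{equation}
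Both sides have weights at least $i+1$. For $i<0$ the only non-zero group is the source for $i=-1$, which is $H^0(C_0,\mathscr N)=\QQ^\rho$.

The map \eqref{eq:slant} factors through $H^i(\Har\Gamma^\circ)$. We claim that the map to this group is bijective for $i\geqslant0$. It is defined, using compactly supported sections, for any fibration over $C_0$ with a section and with simply connected fibres of finite type. Both sides take the stages of the fibrewise Postnikov tower to compatible exact triangles. So it suffices to treat a bundle of spaces $K(\pi,q)$. In that case $\pi_{i+1}$ of the section space is $H_c^{q-1-i}(C_0,\pi)$, and the map is the Poincar\'e duality isomorphism
\[
H^{i+3-q}(C_0,\pi_\QQ^\vee)\longrightarrow H_c^{q-1-i}(C_0,\pi_\QQ)^\vee .
\]
This proves the claim.

By hypothesis and the filtration by $p$, the map $H^i(\Har\Gamma^\circ)\to H^i(\Har U^\circ)$ is bijective for $i\leqslant k-2$. Taking Euler characteristics in \eqref{eq:slant}, we obtain modulo weights $\geqslant k$
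\[
\Log\chi(U^\circ)\equiv\chi\bigl(C_0,\Log\chi(\XX_v)\bigr)(1)-\rho .
\]
The dual of the right side is $\chi_c(C_0,\Log\mathscr V)-\rho$.
\end{proof}

\subsection{Final result}\label{ss:final}
\begin{thm}
Let $X$ satisfy \eqref{star} and let $\XX$ be any smooth projective model of $X$. When $\depth(\beta)\to\infty$, the difference
\[
[M_\beta]\,\LL^{K_{\XX/C}\cdot\beta}-\LL^{2(1-g)}\,\frac{[\widetilde J_\beta]}{\LL^{2|S|}}\,\tau_S(X)
\]
tends to zero in the weight topology.
\end{thm}

\begin{proof}
Suppose first that $\XX$ is adapted. Let $U_\beta$ be the union of the $U^j_\beta$ for $j\in J_\beta$. By Lemma \ref{lem:dim}(3), the codimension of $M_\beta\setminus U_\beta$ tends to infinity, so we may replace $M_\beta$ by $U_\beta$.

Fix $k$ and let the depth be large. By Theorem B, the map $U_\beta\to\widetilde J_\beta$ is smooth and surjective, with connected fibres of dimension
\[
e'=-K_{\XX/C}\cdot\beta+2(1-g)-2|S|.
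\]
Stratify $\widetilde J_\beta$ so that this map is a topological fibre bundle over each stratum. Its direct images with compact support are then variations of mixed Hodge structure. In degrees at least $2e'-k$ they have unipotent monodromy, by Theorem B and \S\ref{ss:cont}. Their pure graded pieces are semisimple, hence constant. After normalisation, the lower degrees contribute only weights less than $-k$. By Proposition \ref{prop:hodge},
\[
[U_\beta]\,\LL^{-e'-2|S|}\equiv[\widetilde J_\beta]\,\LL^{-2|S|}\,\tau_S(X)
\]
modulo weights $\leqslant-k$. This proves the theorem for adapted models.

In general let $\XX'\to\XX$ be an adapted model which coincides with $\XX$ over $C_0$. Then $[M_\beta]=\sum[M_{\beta'}]$, where $\beta'$ runs over the classes on $\XX'$ lying above $\beta$. Their number is bounded, and their depths differ from that of $\beta$ by a bounded amount. The cover $\widetilde J_{\beta'}$ is the pull-back of $\widetilde J_\beta$. The change of variables formula of motivic integration \cite{CNS}, taken over $J_\beta$, gives
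\[
\sum_{\beta'}[\widetilde J_{\beta'}]\,\LL^{-K_{\XX'/\XX}\cdot\beta'}=[\widetilde J_\beta].
\]
So the result for $\XX$ follows from the result for $\XX'$.
\end{proof}

\begin{thebibliography}{99}
\bibitem{BLRT} R. Beheshti, B. Lehmann, E. Riedl and S. Tanimoto, \emph{Rational curves on del Pezzo surfaces in positive characteristic}, arXiv:2110.00596.
\bibitem{BBD} A. Beilinson, J. Bernstein and P. Deligne, \emph{Faisceaux pervers}, Ast\'erisque 100 (1982).
\bibitem{Ber} D. Beraldo, \emph{Stability for holomorphic spheres in rationally connected varieties}, arXiv:2612.51002.
\bibitem{BFG} C. Bernert, L. Faisant and J. Glas, \emph{Motivic counting of curves on split quintic del Pezzo surfaces}, arXiv:2603.27668.
\bibitem{BH} M. Bertucci and S. Howe, \emph{Equidistribution and arithmetic $\Lambda$-distributions}, arXiv:2505.24748.
\bibitem{Bil} M. Bilu, \emph{Motivic Euler products and motivic height zeta functions}, arXiv:1802.06836.
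\bibitem{BB} M. Bilu and T. Browning, \emph{A motivic circle method}, preprint (2023).
\bibitem{Bou} D. Bourqui, \emph{Produit eul\'erien motivique et courbes rationnelles sur les vari\'et\'es toriques}, Compos. Math. 145 (2009).
\bibitem{Bur} A. Burel, \emph{Equidistribution of curves in hypersurfaces of low degree}, arXiv:2611.17120.
\bibitem{CNS} A. Chambert-Loir, J. Nicaise and J. Sebag, \emph{Motivic integration}, Progr. Math. 325, Birkh\"auser, 2018.
\bibitem{CJS} R. Cohen, J. Jones and G. Segal, \emph{Stability for holomorphic spheres and Morse theory}, Contemp. Math. 258 (2000).
\bibitem{DLTT} R. Das, B. Lehmann, S. Tanimoto and P. Tosteson, \emph{Homological stability and Manin's conjecture}, preprint (2025).
\bibitem{DT} R. Das and P. Tosteson, \emph{Homology of spaces of curves on blowups}, arXiv:2405.12968.
\bibitem{Don} S. Donaldson, \emph{The approximation of instantons}, Geom. Funct. Anal. 3 (1993).
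\bibitem{DF} B. Drinovec Drnov\v sek and F. Forstneri\v c, \emph{The Poletsky--Rosay theorem on singular complex spaces}, Indiana Univ. Math. J. 61 (2012).
\bibitem{DGX} Y.-H. Du, B. Guo and S.-Y. Xie, \emph{Algebraic approximation and Oka maps for rationally connected fibrations}, arXiv:2609.11883.
\bibitem{Fai1} L. Faisant, \emph{Geometric Batyrev--Manin--Peyre for equivariant compactifications of additive groups}, arXiv preprint (2021).
\bibitem{Fai2} L. Faisant, \emph{Motivic distribution of rational curves and twisted products of toric varieties}, arXiv:2302.07339.
\bibitem{For} F. Forstneri\v c, \emph{Manifolds of holomorphic mappings from strongly pseudoconvex domains}, Asian J. Math. 11 (2007).
\bibitem{GM} M. Goresky and R. MacPherson, \emph{Stratified Morse theory}, Springer, 1988.
\bibitem{Gou} A. Gournay, \emph{A Runge approximation theorem for pseudo-holomorphic maps}, Geom. Funct. Anal. 22 (2012).
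\bibitem{Hae} A. Haefliger, \emph{Rational homotopy of the space of sections of a nilpotent bundle}, Trans. Amer. Math. Soc. 273 (1982).
\bibitem{Hai} R. Hain, \emph{The de Rham homotopy theory of complex algebraic varieties I}, $K$-Theory 1 (1987).
\bibitem{Kol} J. Koll\'ar, \emph{Rational curves on algebraic varieties}, Springer, 1996.
\bibitem{LRT} B. Lehmann, E. Riedl and S. Tanimoto, \emph{Non-free sections of Fano fibrations}, arXiv:2301.01695.
\bibitem{LT} B. Lehmann and S. Tanimoto, \emph{Classifying sections of del Pezzo fibrations, I and II}, arXiv:1912.04369 and arXiv:2107.04723.
\bibitem{Lod} J.-L. Loday, \emph{Cyclic homology}, 2nd ed., Springer, 1998.
\bibitem{Pey} E. Peyre, \emph{Beyond heights: slopes and distribution of rational points}, in Arakelov geometry and Diophantine applications, Lecture Notes in Math. 2276, Springer, 2021.
\bibitem{Sai} M. Saito, \emph{Mixed Hodge modules}, Publ. Res. Inst. Math. Sci. 26 (1990).
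\bibitem{Seg} G. Segal, \emph{The topology of spaces of rational functions}, Acta Math. 143 (1979).
\bibitem{Tan} S. Tanimoto, \emph{On Manin's conjecture for quartic del Pezzo fibrations}, arXiv:2608.28471.
\bibitem{Tes} D. Testa, \emph{The irreducibility of the spaces of rational curves on del Pezzo surfaces}, J. Algebraic Geom. 18 (2009).
\bibitem{Tot} B. Totaro, \emph{Configuration spaces of algebraic varieties}, Topology 35 (1996).
\end{thebibliography}

\end{document}
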